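\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title{Extreme water waves with arbitrary constant adverse vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strong adverse vorticity prevents unidirectional water waves connected to a laminar flow from reaching stagnation at the crest. We prove that waves of greatest height exist nonetheless. For every constant adverse vorticity we construct solitary waves and long periodic waves with a stagnation point and a $120^\circ$ corner at each crest, and we determine the order of magnitude of their speed and amplitude. When the vorticity is large, the solitary waves are tall and narrow, contain a counter-current, and have profiles close to a parabola.
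\end{abstract}

\maketitle

\section{Introduction}

We study two-dimensional steady gravity waves on an ideal fluid above a flat bed, without surface tension. Units are chosen so that the relative mass flux and the gravitational constant both equal $1$. The relative velocity is $(u,v)$, and the vorticity $v_x-u_y=-\gamma$ is constant and \emph{adverse}, meaning that $\gamma>0$. Counter-currents and overhanging profiles are allowed.

All waves below are symmetric, and their height decreases strictly along the surface from crest to trough. They are either periodic (Stokes waves) or tend to a laminar flow at infinity (solitary waves). Such a wave is \emph{extreme} if it is smooth away from its crests, and the velocity is continuous and vanishes at the crests.

Without vorticity, extreme waves were constructed in \cite{Toland,AT1}, and Stokes' conjecture that they have a $120^\circ$ corner was proved in \cite{AFT,Plotnikov}. With vorticity, much is known about the local shape of an extreme wave if there is one \cite{Varvaruca,VW2,DY,DPY}. Existence has been obtained by following a bifurcation branch from a laminar flow until the crest stagnates. This works for favourable vorticity \cite{KL,CSV2} and, as noted in \cite{LW}, for small adverse vorticity.

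For strong adverse vorticity the branches behave differently. Lokharu and Wheeler \cite{LW} showed that if $\gamma>\gamma_\star\approx1.37$, then unidirectional waves connected to a laminar flow satisfy $u\ge\frac12\gamma y$ on the surface. The global theories \cite{CSV1,HW} continue past bottom stagnation, but give crest stagnation only as one of several alternatives. In the periodic cases treated in \cite{Goncalves,CH}, the branch ends with a self-intersecting surface instead; see also \cite{HurW,DdPMW} for overhanging waves. Our first result is that there is nevertheless no vorticity threshold for the existence of extreme waves. We write $A\asymp B$ if $A/B$ lies between two positive absolute constants.

\begin{theorem}\label{thm:main}
For every $\gamma>0$ there is an extreme solitary wave with a corner of $120^\circ$ at its crest. The surface speed $U$ and the depth $d$ at infinity, and the height $\hat y$ of the crest, satisfy
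\begin{equation}\label{eq:size}
U\asymp1+\sqrt\gamma,\qquad d\asymp\frac1{1+\sqrt\gamma},\qquad \hat y-d\asymp1+\gamma .
\end{equation}
Moreover, there is an absolute constant $c_0>0$ such that for every $\gamma>0$ and $\hat u\in(0,c_0]$ there is a smooth solitary wave with crest speed $\hat u$ which satisfies \eqref{eq:size}.
\end{theorem}

This agrees with numerical evidence. Vanden-Broeck \cite{VB} computed families of solitary waves that do not bifurcate from a shear flow. Dyachenko and Hur \cite{DH} found that periodic branches can pass through self-intersecting profiles and then become physical again. Our construction also gives periodic waves.

\begin{theorem}\label{thm:stokes}
For every $\gamma>0$ there are extreme Stokes waves of arbitrarily large wavelength, with a corner of $120^\circ$ at each crest.
\end{theorem}

The unidirectional solitary waves of \cite{LW} have amplitude $O(\gamma^{-2})$. By \eqref{eq:size}, our waves have amplitude of order $\gamma$, which is of the order of $\gamma^{3/2}$ times their depth. The next result describes their shape.

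\begin{theorem}\label{thm:shape}
The extreme solitary waves constructed in Theorem~\ref{thm:main}, with crest at $x=0$, have the following properties.
\begin{itemize}
\item[(i)] For each $\delta\in(0,1)$,
\[
\gamma|x|=\sqrt{2(\hat y-y)}+o(\sqrt\gamma)\qquad\text{as }\gamma\to\infty,
\]
uniformly on the part of the surface where $y-d\ge\delta(\hat y-d)$.
\item[(ii)] If $\gamma$ is sufficiently large, then $u$ changes sign on the vertical line below the crest. In particular there is a stagnation point inside the fluid.
\end{itemize}
\end{theorem}

The parabola in (i) is the surface of the elementary exact flow $(u,v)=(1/\gamma,-\gamma x)$, in which every particle falls freely.

Instead of continuing at fixed vorticity, we bifurcate from an irrotational stream and switch the vorticity on only once the crest speed is below half the trough speed. The main step is an a priori bound for such waves, Proposition~\ref{prop:speed}, which assumes nothing about the slope; compare the conditional bounds for small $\gamma$ in \cite{HS}. The bound rests on two facts. A tall wave needs a wide base to carry its weight, and a wide base cannot be joined to a much thinner layer. We do not decide whether the profiles are graphs, or whether Theorem~\ref{thm:stokes} holds for every wavelength.

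\section{Problem formulation}

Let $\psi$ be the stream function, so that $(u,v)=(\psi_y,-\psi_x)$. The steady Euler equations in the fluid domain $D$ with free surface $\mathcal S$ reduce to
\begin{equation}\label{eq:phys}
\Delta\psi=\gamma\ \text{ in }D,\qquad \psi=0\ \text{ on }y=0,\qquad \psi=1,\quad\tfrac12|\nabla\psi|^2+y=r\ \text{ on }\mathcal S,
\end{equation}
where $r$ is the Bernoulli constant. As in \cite{CSV1}, we view $z=x+iy$ as a holomorphic function of $\zeta=\xi+i\eta$ in the strip $0<\eta<1$. We take $z(0)=0$ and write
\[
z'=e^{\tau-i\vartheta},\qquad\text{so that}\qquad \tau_\xi=-\vartheta_\eta,\quad\tau_\eta=\vartheta_\xi .
\]
The lines $\eta=0$, $\eta=1$ and $\xi=0$ are called the bed, the top and the axis. The crest corresponds to $\zeta=i$. We put $\hat y=y(0,1)$ and $s=\hat y-y$.

Let $\gamma\ge0$, $L\ge4$ and $\hat u>0$. A \emph{monotone solution} is a pair $(z,\psi)$, smooth on the closed strip, with the following properties. The functions $\tau$ and $\psi$ are even and $2L$-periodic in $\xi$, and $\vartheta$ vanishes on the bed and on the lines $\xi=0,L$. Further,
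\begin{subequations}\label{eq:conf}
\begin{gather}
\Delta\psi=\gamma|z'|^2,\qquad\psi(\xi,0)=0,\qquad\psi(\xi,1)=1,\label{eq:poisson}\\
W:=\psi_\eta=q|z'|\quad\text{on the top, where } q=\sqrt{\hat u^2+2s},\label{eq:bern}\\
\tau_\xi\le0,\quad0<\vartheta<\pi\quad\text{on the top for }0<\xi<L.\label{eq:mono}
\end{gather}
\end{subequations}
Here $q=q(\xi)$ is the speed on the surface, and we set $U=q(L)$. We do not require $z$ to be injective. When it is, we obtain a solution of \eqref{eq:phys} with $r=\frac12\hat u^2+\hat y$. Constants implied by $\lesssim$ and $\gtrsim$ are absolute unless stated otherwise.

\section{Preliminaries}\label{s:prelim}

Throughout this section $(z,\psi)$ is a monotone solution and $R=(0,L)\times(0,1)$. Since $\tau_\eta=0$ on the bed, the maximum principle gives $\tau_\xi\le0$ and $0<\vartheta<\pi\eta$ in $R$. Hence $x_\eta=-y_\xi>0$ in $R$, and $x>0$ for $0<\xi\le L$. The function $\psi_\xi$ is superharmonic in $R$ and vanishes on $\partial R$, so $\psi_\xi\ge0$. Together with \eqref{eq:bern} this yields
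\begin{equation}\label{eq:basic}
W_\xi\le0,\qquad (q^3)_\xi=3W\sin\vartheta,\qquad-\tau_\xi\ge|y_\xi|/q^2
\end{equation}
on the top of $R$. Solving \eqref{eq:poisson}, we find
\begin{equation}\label{eq:T}
W=1+\gamma\T,\qquad\T(\xi)=\int_0^1\!\!\int_\R\mathcal P(\xi-\xi',\eta)\,|z'(\xi'+i\eta)|^2\dd\xi'\dd\eta,
\end{equation}
where $\mathcal P(\xi,\eta)=\sin\pi\eta/(2\cosh\pi\xi+2\cos\pi\eta)$ is the Poisson kernel of the strip.

The complex velocity is $w=u-iv=(\psi_\eta+i\psi_\xi)/z'$. By \eqref{eq:poisson},
\[
F=w-\gamma y\qquad\text{and}\qquad H=w-i\gamma x
\]
are holomorphic. On the top we have
\begin{equation}\label{eq:w}
w=qe^{i\vartheta},\qquad wz'=W,\qquad w^2z'=q^2\overline{z'} .
\end{equation}
The harmonic function $V=\Im F$ equals $q\sin\vartheta$ on the top and vanishes on the other sides of $R$. From $V_\eta=(\Re F)_\xi$ we get
\begin{equation}\label{eq:robin}
V_\eta=\Big(\frac{\gamma|z'|}q+\frac{x_\xi}{q^2}-\vartheta_\xi\Big)V\quad\text{on the top}.
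\end{equation}
By \eqref{eq:robin} and the Hopf lemma, the strict inequalities in \eqref{eq:mono} follow as soon as $0\le\vartheta\le\pi$ and $\sin\vartheta\not\equiv0$ on the top.

We measure the size of the fluid domain by the positive nonincreasing functions
\[
a(t)=z'(i-it),\quad0\le t\le1,\qquad\qquad b(\xi)=z'(\xi),\quad0\le\xi\le L .
\]
Note that $a(1)=b(0)$. Put $\rho=\max(\xi,1-\eta)$. For $0<t\le1$, the set $\Gamma_t=\{\zeta\in\overline R:\rho=t\}$ is a path joining the axis to the point $t+i$.

\begin{lemma}\label{lem:harnack}
We have $-\pi\le b'/b\le0$, and $|z'|\asymp a(t)\asymp a(t/2)$ on $\Gamma_t$. Moreover, $|z'(\xi+i\eta)|\lesssim b(\xi)$ for $1\le\xi\le L$, and $|z'(\xi+i\eta)|\gtrsim b(\xi)$ for $1\le\xi\le L-1$.
\end{lemma}

\begin{proof}
The first claim follows from $0<\vartheta<\pi\eta$. Reflecting $\vartheta$ across the bed, we get $|\nabla\tau|=|\nabla\vartheta|\lesssim1/(1-\eta)$. This compares $a(t)$ with $a(t/2)$, and with $|z'|$ on the horizontal part of $\Gamma_t$. For $0\le\xi_1<\xi_2\le L$ we also have
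\[
\Big|\partial_\eta\int_{\xi_1}^{\xi_2}\tau\dd\xi\Big|=|\vartheta(\xi_2,\eta)-\vartheta(\xi_1,\eta)|\le\pi .
\]
Now $\tau(t,\eta)$ lies between the averages of $\tau(\cdot,\eta)$ over $(0,t)$ and $(t,2t)$. If $\eta\ge1-t$, these change by at most $\pi$ when $\eta$ is replaced by $1-t$. This treats the vertical part of $\Gamma_t$. The last two claims follow in the same way, by moving the averages over $(\xi-1,\xi)$ and $(\xi,\xi+1)$ down to the bed.
\end{proof}

The natural length scale of the wave is
\[
\ell=\frac{U^2}{1+\gamma U}.
\]

\begin{lemma}\label{lem:upper}
For $0<t\le1$,
\begin{equation}\label{eq:gravity}
a(t)\lesssim t\sup_{0\le\xi\le L}\frac{q(\xi)^2}{t^2+\min(\xi,1)^2}.
\end{equation}
Moreover, $ta(t)\lesssim\ell$, $|w|\lesssim U$ and $U\ell\gtrsim1$. In particular $U\gtrsim1$.
\end{lemma}

\begin{proof}
Map the quadrant $\{\omega=X-iY:X,Y>0\}$ onto $R$ by the Schwarz--Christoffel formula
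\[
\zeta=i+\frac1{K}\int_0^\omega\frac{\mathrm d\omega'}{\sqrt{(1+\omega'^2)(1+k^2\omega'^2)}} .
\]
Here $K=K(k)$ is the complete elliptic integral and $K(\sqrt{1-k^2})=LK$, so that $k^2\le\frac12$ and $1\le K\le2$. The top of $R$ corresponds to $Y=0$, where $\xi\le X$ and $\mathrm d\xi/\mathrm dX\gtrsim1/(1+X^2)$. The point $i-it$ corresponds to $-iY$ with $Y\asymp t$ and $Y\le1$.

The functions $z'$ and $\log z'$ are real on $X=0$, so they extend by reflection to bounded holomorphic functions in the lower half-plane. Represent $\log z'$ by the boundary values of its real part, and $z'$ by those of its imaginary part. Differentiating at $-iY$ gives
\[
-\partial_Y\log a=\frac2\pi\int_0^\infty\frac{-\tau_X\,X}{X^2+Y^2}\dd X,\qquad
-\partial_Ya=\frac{4Y}\pi\int_0^\infty\frac{|y_\xi|\,X}{(X^2+Y^2)^2}\dd X .
\]
By \eqref{eq:basic}, $-\tau_X\gtrsim|y_\xi|/(q^2(1+X^2))$. Dividing the second formula by the first, we obtain
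\[
a\lesssim Y\sup_X\frac{q^2(1+X^2)}{X^2+Y^2},
\]
which implies \eqref{eq:gravity}. In particular $ta(t)\lesssim U^2$.

Restricting \eqref{eq:T} to $0<\xi'<t$ and $t/2<1-\eta<3t/4$ gives $\T(t)\gtrsim ta(t)^2$. Since $\gamma\T(t)\le W(t)\lesssim Ua(t)$, it follows that $\gamma ta(t)\lesssim U$. Thus $ta(t)\lesssim\ell$, and $1\le W(1)\lesssim U\ell$.

Finally, $u$ and $v$ are harmonic and bounded by $U$ on the top. On the bed, $v=0$ and $0\le u_\eta=\gamma b\lesssim U$. Hence $|w|\lesssim U$.
\end{proof}

The next identity combines the balance of vertical momentum with the circulation theorem.

\begin{lemma}\label{lem:force}
The harmonic function $\Lambda(\zeta)=\Re\int_0^\zeta(\gamma H^2-2H)z'\dd\zeta$ vanishes on the axis, and
\begin{equation}\label{eq:force}
\Lambda=\gamma q^2x-\tfrac13\gamma^3x^3-2I\quad\text{on the top, where }I(\xi)=\int_0^\xi W\dd\xi' .
\end{equation}
Consequently, for $0<t\le1$,
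\begin{equation}\label{eq:weight}
q(t)^3-\hat u^3\le3I(t)\lesssim U(1+\gamma U)\,ta(t).
\end{equation}
\end{lemma}

\begin{proof}
On the axis $H$ is real and $\mathrm dz$ is imaginary. Along the top, \eqref{eq:w} gives
\[
\Re(H\dd z)=W\dd\xi-\gamma x\dd s,\qquad\Re(H^2\dd z)=(q^2-\gamma^2x^2)\dd x .
\]
Since $\mathrm d(q^2)=2\dd s$, this proves \eqref{eq:force}. The curve $z(\Gamma_t)$ has length $\lesssim ta(t)\lesssim\ell$. Hence $|x|\lesssim ta(t)$ and $\gamma|x|+|H|\lesssim U$ on $\Gamma_t$. Computing $\Lambda(t+i)$ by integration along $\Gamma_t$, we get the second inequality in \eqref{eq:weight}. The first follows from \eqref{eq:basic}.
\end{proof}

\section{Proof of the main results}

We call a monotone solution \emph{admissible} if
\[
\hat u\le U/2\qquad\text{and}\qquad W(L)\le3 .
\]
The second condition is a temporary truncation, removed in Proposition~\ref{prop:long}. We first show that an admissible solution has a wide base.

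\begin{lemma}\label{lem:base}
Admissible solutions satisfy $b(0)\asymp\ell$ and $q(1)\asymp U$.
\end{lemma}

\begin{proof}
We have $W(1)\asymp q(1)b(0)$, $q(1)\le U$ and $b(0)\lesssim\ell$. It therefore suffices to prove $W(1)\gtrsim U\ell$. If $q(1)\ge3U/4$, this follows from \eqref{eq:weight} with $t=1$.

Otherwise $q(\xi_*)=3U/4$ for some $\xi_*\in(1,L)$. If $\xi_*\le L-1$, then
\[
U^2\lesssim\tfrac12\big(U^2-q(\xi_*)^2\big)\le y(\xi_*,1)\lesssim b(\xi_*),
\]
and so $W(1)\ge W(\xi_*)\gtrsim Ub(\xi_*)\gtrsim U^3$. If $\xi_*>L-1$, then $W(1)\ge\int_{\xi_*}^LW\dd\xi\gtrsim U^3$ by \eqref{eq:basic}. Since $U^3\ge U\ell$, the claim holds in both cases.
\end{proof}

The next lemma shows that $b$ cannot take values much smaller than $U/\gamma$ but much larger than $1/U$.

\begin{lemma}\label{lem:gap}
There is an absolute constant $\theta>0$ such that, for admissible solutions and $1\le\xi_0\le L-1$,
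\[
\gamma b(\xi_0)\le\theta U\quad\text{implies}\quad Ub(\xi_0)\lesssim1 .
\]
\end{lemma}

\begin{proof}
Write $p=b(\xi_0)$, and recall that $\gamma p\lesssim U$ and $p\lesssim U^2$. We use the holomorphic function
\[
G=\gamma z'^2+2iF_\zeta z',
\]
which is a multiple of the classical Hopf differential $\psi_{zz}z'^2$. On the bed $\Re G=\gamma b^2$. On the top, differentiating $F=qe^{i\vartheta}-\gamma y$ gives
\[
\Re G=\gamma|z'|^2-2W\vartheta_\xi,\qquad\Im G=2|z'|^2q^{-1}\sin\vartheta .
\]

Translate a fixed smooth nonnegative bump function so that it is supported in $(\xi_0,\xi_0+1)$, and let $\varphi$ be its even $2L$-periodic extension. Let $\Psi$ be the periodic harmonic function with $\Psi=0$ on the bed and $\Psi_\eta=\varphi$ on the top. Explicitly,
\[
\Psi_\eta(\cdot,0)=\varphi*\tfrac12\operatorname{sech}\tfrac{\pi\xi}2,\qquad\Psi(\cdot,1)=\varphi*\tfrac1\pi\log\coth\tfrac{\pi|\xi|}4 .
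\]
Green's identity and the relation $(\Re G)_\eta=-(\Im G)_\xi$ yield
\begin{equation}\label{eq:green}
\gamma\int_0^Lb^2\,\Psi_\eta(\xi,0)\dd\xi=\int_0^L\big(\varphi\Re G-\Psi_\xi\Im G\big)(\xi,1)\dd\xi .
\end{equation}
Since $W_\xi\le0$ and $0\le\vartheta\le\pi$,
\[
\int_0^L\varphi\Re G\dd\xi=\int_0^L\big(\gamma|z'|^2\varphi+2\vartheta\,(W\varphi)_\xi\big)\dd\xi\lesssim\gamma p^2+Up\lesssim Up .
\]
The kernel $\log\coth(\pi|\xi|/4)$ is convex on each half-line. Hence $\Psi(\cdot,1)$ is even and convex on $(-\xi_0,\xi_0)$, and $\Psi_\xi\Im G\ge0$ on $(0,\xi_0)$. On $(\xi_0,L)$ we have $\Im G\lesssim p^2/U\lesssim Up$ by Lemma~\ref{lem:base}, while $\int_0^L|\Psi_\xi|\dd\xi\lesssim1$. So the right side of \eqref{eq:green} is $\lesssim Up$.

Since $\Psi_\eta(\xi,0)\gtrsim e^{-\pi|\xi-\xi_0|/2}$ and $|b'/b|\le\pi$, we have the two bounds
\[
\gamma b(\xi)^2\lesssim Up\,e^{\pi|\xi-\xi_0|/2},\qquad\gamma b(\xi)^2\le\gamma p^2e^{2\pi|\xi-\xi_0|}
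\]
on $[0,L]$. Their geometric mean with weights $\frac34$ and $\frac14$ is
\begin{equation}\label{eq:interp}
\gamma b(\xi)^2\lesssim Up\,(\gamma p/U)^{1/4}e^{7\pi|\xi-\xi_0|/8}.
\end{equation}

We insert this in \eqref{eq:T}. The kernel $\mathcal P$ has integral $\frac12$ over the strip, and $\mathcal P\lesssim(1-\eta)e^{-\pi|\xi|}$ for $|\xi|\ge\frac12$. Near the crest, Lemmas~\ref{lem:harnack}, \ref{lem:upper} and \ref{lem:base} give
\[
\int_0^1\!\!\int_0^1(1-\eta)|z'|^2\dd\xi\dd\eta\lesssim\int_0^1t^2a(t)^2\dd t\lesssim\ell^2\lesssim b(0)^2,
\]
while $|z'|\lesssim b(\xi)$ for $\frac12\le\xi\le L$. Therefore
\[
\gamma\T(\xi_0)\lesssim\gamma\int_0^Le^{-\pi|\xi-\xi_0|}b(\xi)^2\dd\xi\lesssim Up\,(\gamma p/U)^{1/4}.
\]
On the other hand $1+\gamma\T(\xi_0)=W(\xi_0)\gtrsim Up$. If $\gamma p/U$ is small, the term $\gamma\T(\xi_0)$ can be absorbed, which leaves $Up\lesssim1$.
\end{proof}

\begin{proposition}\label{prop:speed}
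Admissible solutions satisfy $U\asymp1+\sqrt\gamma$ and $\ell\asymp1/U$.
\end{proposition}

\begin{proof}
We claim that $U\ell\lesssim1$. If $\gamma b(1)\le\theta U$, this follows from Lemmas~\ref{lem:base} and \ref{lem:gap}. Otherwise $\gamma>0$, and it suffices to show $U^2/\gamma\lesssim1$. If $\gamma b(\xi_0)=\theta U$ for some $\xi_0\in[1,L-1]$, this follows from Lemma~\ref{lem:gap}. In the remaining case $\gamma b(L-1)>\theta U$, and \eqref{eq:T} gives
\[
U^2/\gamma\lesssim\gamma b(L-1)^2\lesssim\gamma\T(L)=W(L)-1\le2 .
\]
By Lemma~\ref{lem:upper} we now have $U\ell\asymp1$. This means $U^3\asymp1+\gamma U$, and so $U\asymp1+\sqrt\gamma$.
\end{proof}

\begin{proposition}\label{prop:reg}
For admissible solutions with $\gamma\le\gamma_0$,
\begin{equation}\label{eq:reg}
1\le W\lesssim1,\qquad q\asymp\hat u+\min(\xi,1)^{1/3},\qquad1\lesssim|z'|\lesssim\frac1{\hat u+\min(\rho,1)^{1/3}}
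\end{equation}
for $0\le\xi\le L$, with constants depending only on $\gamma_0$. For each $\delta>0$, every derivative of $z$ and $\psi$ is bounded on the set where $\hat u+\rho\ge\delta$, uniformly over these solutions.
\end{proposition}

\begin{proof}
In this proof constants may depend on $\gamma_0$. By Proposition~\ref{prop:speed}, $\hat y\lesssim b(0)+U^2\lesssim1$. Since $\int_0^1a\dd t=\hat y$, every interval $[t_1,1]$ contains a point where $ta(t)\le\hat y/\log(1/t_1)$. Also $(2s)^{3/2}\le q^3-\hat u^3$ on the top. Hence \eqref{eq:weight} and the monotonicity of $s$ and $W$ give
\[
s(t_1,1)^{3/2}\lesssim\frac1{\log(1/t_1)},\qquad s(\xi,1)^{3/2}\lesssim W(0)\,\xi .
\]
Given $\varepsilon>0$, we can thus choose $t_1=t_1(\varepsilon,\gamma_0)$ with $s(t_1,1)\le\varepsilon$.

The function $\psi-\gamma y^2/2$ is harmonic and vanishes on the bed. The corresponding Dirichlet--Neumann operator on the top is
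\[
f\mapsto f+\frac\pi4\,\mathrm{p.v.}\!\int_\R\frac{f(\xi)-f(\xi')}{\sinh^2(\pi(\xi-\xi')/2)}\dd\xi' .
\]
It follows that
\[
W(0)=1+\frac{\gamma\hat y^2}2+\frac{\pi\gamma}8\int_\R\frac{s(\xi,1)^2}{\sinh^2(\pi\xi/2)}\dd\xi ,
\]
and therefore
\[
W(0)\lesssim\frac1{t_1}+\int_0^\infty\frac{\min\big(\varepsilon,(W(0)\xi)^{2/3}\big)^2}{\xi^2}\dd\xi\lesssim\frac1{t_1}+\sqrt\varepsilon\,W(0).
\]
Taking $\varepsilon$ small, we get $W\le W(0)\lesssim1$.

The upper bound on $q$ now follows from \eqref{eq:basic}, and \eqref{eq:gravity} then gives $a(t)\lesssim t^{-1/3}$ for $t\ge\hat u^3$. By the maximum principle, $1/U\le|z'|\le W(0)/\hat u$. With Lemma~\ref{lem:harnack} this proves the bounds on $|z'|$, and the lower bound on $q=W/|z'|$ follows.

Where $\hat u+\rho\ge\delta$, both $\nabla\psi$ and $\Delta\psi$ are bounded, so $W$ is locally bounded in $C^\alpha$ for $0<\alpha<1$. As $\log q$ is Lipschitz there, the trace $\tau=\log W-\log q$ is locally bounded in $C^\alpha$, and hence so is $z'$. Applying Schauder estimates to \eqref{eq:poisson} and repeating the argument gains one derivative at each step.
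\end{proof}

Using Lemmas~\ref{lem:upper} and \ref{lem:base}, fix an absolute constant $c_0\in(0,\frac12]$ such that $U\ge4c_0$ for all monotone solutions and $q(1)\ge2c_0$ for all admissible ones.

\begin{proposition}\label{prop:exist}
Let $\gamma>0$, $L\ge4$ and $0<\hat u\le c_0$. There is an admissible solution with crest speed $\hat u$ and some vorticity $\gamma'\in(0,\gamma]$, such that either $\gamma'=\gamma$ or $W(L)=3$.
\end{proposition}

\begin{proof}
Following the treatment of irrotational waves in \cite{KN1}, we use a theorem of Dancer \cite{Dancer}. Let $\mathcal K$ be a closed generating cone in a Banach space, and let $\mathcal F\colon[0,\infty)\times\mathcal K\to\mathcal K$ be completely continuous, with $\mathcal F(0,\cdot)=0$ and $\mathcal F(\cdot,0)=0$. Suppose that $\mathcal F(\mu,e)=\mu Be+o(\|e\|)$ as $e\to0$, locally uniformly in $\mu$, where $B$ is a compact linear operator with spectral radius $1/\mu_0>0$. Then there is an unbounded connected set $\mathcal C$ of solutions of $e=\mathcal F(\mu,e)$ which contains $(\mu_0,0)$. It contains $(\mu,0)$ only if $1/\mu$ is an eigenvalue of $B$ with an eigenvector in $\mathcal K$.

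We take the space of pairs $e=(f,c)\in C[0,L]\times\R$ with $f(0)=f(L)=0$, and the cone $f,c\ge0$. For $\mu>0$ put $\hat u=\mu^{-1/3}$, and prescribe
\[
\tau(\xi,1)=c-\log\hat u-\int_0^\xi f\dd\xi' .
\]
Extend $\tau$ to an even periodic harmonic function with $\tau_\eta=0$ on the bed. This determines $z$, and then $\T$ by \eqref{eq:T}. As in Section~\ref{s:prelim}, $\T$ is nonincreasing on $[0,L]$. On the top $\vartheta=Nf\ge0$, where the compact operator $N$ multiplies $\sin(n\pi\xi/L)$ by $\tanh(n\pi/L)/(n\pi/L)$.

Choose a continuous function $\chi\colon\R\to[0,1]$ with $\chi=0$ on $(-\infty,2]$ and $\chi=1$ on $[4,\infty)$. On the top define
\[
q^2=\hat u^2+2\int_0^\xi e^\tau\sin(\min(\vartheta,\pi))\dd\xi',\qquad
\gamma'=\min\Big\{\gamma\chi\Big(\frac{q(L)}{\hat u}\Big),\frac2{\T(L)}\Big\},\qquad W=1+\gamma'\T,
\]
and set
\[
\mathcal F(\mu,e)=\Big(\frac{q_\xi}q-\frac{W_\xi}W,\ \log W(0)\Big),\qquad\mathcal F(0,e)=0 .
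\]
This map preserves the cone. It is completely continuous, since on bounded sets $\vartheta$ is bounded in $C^\alpha$ and $\T$ in $C^{2,\alpha}$. On bounded sets we also have $q^2/\hat u^2=1+O(\mu\|e\|)$, so that $\gamma'=0$ when $\mu\|e\|$ is small. Thus the theorem applies with $Be=(Nf,0)$ and $\mu_0=(\pi/L)\coth(\pi/L)<2$. The only trivial point of $\mathcal C$ is $(\mu_0,0)$.

At a nontrivial fixed point we have $q|z'|=W$ on the top and $f\not\equiv0$. If in addition $\vartheta\le\pi$, the solution is smooth by the bootstrap above, and $0<\vartheta<\pi$ by the remark following \eqref{eq:robin}. So $\max\vartheta$ never equals $\pi$ on $\mathcal C$. By connectedness, all nontrivial points of $\mathcal C$ are monotone solutions with vorticity $\gamma'$ and with $W(L)\le3$.

Suppose that $\mu$ is bounded on $\mathcal C$. Where $\gamma'=0$ we have $c=0$ and $f=q^{-3}\sin\vartheta\le\mu$. Where $\gamma'>0$ the solution is admissible, and $e$ is bounded by Proposition~\ref{prop:reg}. Then $\mathcal C$ is bounded, a contradiction. Hence every $\hat u\in(0,c_0]$ occurs on $\mathcal C$. For these values $U/\hat u\ge4$, so $\chi=1$ and the claim follows.
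\end{proof}

Letting $\hat u\to0$ along a subsequence, we extend Proposition~\ref{prop:exist} to $\hat u=0$. Indeed, by Proposition~\ref{prop:reg}, $z$ and $\psi$ converge uniformly on $\overline R$, and smoothly away from the crest. The limit satisfies \eqref{eq:force} and all the estimates above. It also satisfies \eqref{eq:conf} away from the crests; the strict inequalities persist by \eqref{eq:robin}, because $q(1)\ge2c_0$.

We next let the period tend to infinity, as was done for irrotational waves in \cite{AT2}.

\begin{proposition}\label{prop:long}
Fix $\gamma>0$ and $\hat u\in[0,c_0]$. Let $(z_n,\psi_n)$ be the solutions just constructed with $L=n$, and let $\gamma_n$ be their vorticities. Along a subsequence, $\gamma_n=\gamma$, the maps $z_n$ are injective, and $(z_n,\psi_n)$ converges to a solitary wave with crest speed $\hat u$. Its surface speed at infinity is $U=\lim U_n$, and its depth $d$ satisfies $1\le Ud<2$.
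\end{proposition}

\begin{proof}
Pass to a subsequence such that $\gamma_n\to\gamma_\infty$ and $(z_n,\psi_n)\to(z,\psi)$ locally uniformly, and smoothly away from $\zeta=i$. Since $q(1)\ge2c_0>\hat u$, the limit satisfies \eqref{eq:mono} for all $\xi>0$. The functions $y$ and $\psi$ are bounded and monotone in $\xi>0$, with bounded derivatives for $\xi\ge1$. So as $\xi\to\infty$ the solution converges smoothly to a laminar flow:
\[
z'\to d>0,\qquad q\to U,\qquad W\to Ud=1+\tfrac12\gamma_\infty d^2 .
\]

We first show that this flow is not subcritical; compare \cite{HW}. Apply Green's identity to $V>0$ and $\sin(\kappa(\xi-\xi_1))\sinh(\kappa\eta)$ on the rectangle $\xi_1<\xi<\xi_1+\pi/\kappa$, where $\xi_1,\kappa>0$. The vertical sides contribute terms of one sign, and we find that the coefficient in \eqref{eq:robin} is less than $\kappa\coth\kappa$ somewhere on the top of the rectangle. Letting $\xi_1\to\infty$ and then $\kappa\to0$ gives
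\begin{equation}\label{eq:super}
\gamma_\infty Ud+d\le U^2 .
\end{equation}
Thus $\gamma_\infty d^2<Ud=1+\frac12\gamma_\infty d^2$, which implies $Ud<2$. Since $W_n$ is nonincreasing, $W_n(n)<2$ for large $n$. Hence $\gamma_n=\gamma$.

Next we show that the trough depths $\check y_n=y_n(n,1)$ tend to $d$, by a flow force comparison in the spirit of \cite{KN2}. By \eqref{eq:w}, $\Im(F^2z')=-(q^2-\gamma^2y^2)y_\xi$ on the top, and this quantity vanishes on the bed. Therefore, for each of our solutions,
\[
S=\Im\int_\xi^{\xi+i}F^2z'\dd\zeta+\int_0^{y(\xi,1)}(2r-2y-\gamma^2y^2)\dd y
\]
is independent of $\xi\in(0,L]$. Define
\[
\sigma(h)=\frac{(1-\gamma h^2/2)^2}h+\int_0^h(2r-2y-\gamma^2y^2)\dd y .
\]
On the line $\xi=n$ the function $F_n$ is real, and $\int F_n\dd y=1-\gamma\check y_n^2/2$. The Cauchy--Schwarz inequality gives $S_n\ge\sigma_n(\check y_n)$. For the limit, letting $\xi\to\infty$ gives $S=\sigma(d)$. Every limit point $h$ of $(\check y_n)$ thus satisfies $0<h\le d$ and $\sigma(h)\le\sigma(d)$. However,
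\[
\sigma'(h)=2r-2h-(1/h+\gamma h/2)^2
\]
is strictly concave, with $\sigma'(d)=0$ and $\sigma''(d)=2(U^2-\gamma Ud-d)/d\ge0$ by \eqref{eq:super}. So $\sigma'<0$ on $(0,d)$, and $h=d$. In particular $U_n\to U$.

It follows that the oscillation of $y_n(\cdot,1)$ on $[\xi_1,n]$ is arbitrarily small if $\xi_1$ and then $n$ are large. By the bounds on derivatives, $\sin\vartheta_n$ is small there too. Since $\vartheta_n(n,1)=0$, we get $\vartheta_n<\pi/2$, and $x_n(\cdot,1)$ increases on $[\xi_1,n]$. On $[0,\xi_1]$ it is uniformly bounded, whereas $x_n(n,1)\to\infty$. Hence
\[
0<x_n(\xi,1)<x_n(n,1)\qquad\text{for }0<\xi<n .
\]
As $y_n$ is strictly decreasing along the top, $z_n$ maps $\partial R$ injectively onto a Jordan curve. By the argument principle and reflection, $z_n$ is injective on the closed strip. The limit $z$ is injective in the open strip by Hurwitz's theorem. It is injective on the top because $x>0$ and $y_\xi<0$ for $\xi>0$.
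\end{proof}

It remains to find the angle at the crest. We use the monotonicity formula of V\u arv\u aruc\u a and Weiss \cite{VW1,VW2}. Degenerate blow-up limits are excluded by \eqref{eq:reg}.

\begin{lemma}\label{lem:corner}
For the periodic and solitary waves of Proposition~\ref{prop:long} with $\hat u=0$, the velocity tends to zero at the crest, and $\vartheta(\xi,1)\to\pi/6$ as $\xi\downarrow0$.
\end{lemma}

\begin{proof}
Constants may depend on $\gamma$. Put $Z=z-z(i)$ and $\phi=1-\psi$. By \eqref{eq:reg}, near the crest we have $|z'|\lesssim|\zeta-i|^{-1/3}$, and $s=q^2/2\asymp|\xi|^{2/3}$ on the top. Apply the maximum principle to the positive harmonic function $s$ and to the bounded holomorphic function $w+\gamma s$. This gives
\[
s\asymp|Z|\asymp|\zeta-i|^{2/3},\qquad|w|\lesssim|\zeta-i|^{1/3}.
\]
Thus $\phi$ is Lipschitz in $\zeta$. In physical variables, $|\nabla\phi|\lesssim|Z|^{1/2}$ and $|\phi|\lesssim|Z|^{3/2}$.

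Work in the physical plane, and let $B_t$ and $C_t$ be the parts of the fluid where $|Z|<t$ and $|Z|=t$. The function
\[
M(t)=t^{-3}\int_{B_t}\big(|\nabla\phi|^2+2s\big)-\tfrac32t^{-4}\int_{C_t}\phi^2
\]
is bounded for small $t$. The vector field $(|\nabla\phi|^2+2s)Z-2(Z\cdot\nabla\phi)\nabla\phi$ is tangent to the free surface and has divergence $6s+2\gamma Z\cdot\nabla\phi$. Integrating this over $B_t$, and using $\int_{B_t}|\nabla\phi|^2=t^{-1}\int_{C_t}\phi\,Z\cdot\nabla\phi+\gamma\int_{B_t}\phi$, we obtain
\[
M'(t)=2t^{-5}\int_{C_t}\big(Z\cdot\nabla\phi-\tfrac32\phi\big)^2+O(t^{-1/2})
\]
for almost every small $t$. Hence
\begin{equation}\label{eq:weiss}
\int_{B_t}|Z|^{-5}\big(Z\cdot\nabla\phi-\tfrac32\phi\big)^2<\infty .
\end{equation}

Let $t_n\downarrow0$, and set $Z_n(\zeta)=t_n^{-2/3}Z(i+t_n\zeta)$ and $\phi_n(\zeta)=t_n^{-1}\phi(i+t_n\zeta)$. Along a subsequence these converge locally uniformly on the closed lower half-plane, to $Z_0$ and $\phi_0$. The holomorphic function $Z_0$ satisfies $|Z_0|\asymp|\zeta|^{2/3}$, and $Z_0'\ne0$ by Hurwitz's theorem. Away from the origin $\Delta\phi_n\to0$, so $\phi_n$ converges locally in $C^{1,\alpha}$ up to the real axis. The limit is Lipschitz and harmonic and vanishes on the real axis. Thus $\phi_0=-W(0+)\Im\zeta$, where $W(0+)\ge1$.

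The integral \eqref{eq:weiss} is invariant under this scaling, so its integrand vanishes in the limit. This says that $\Im(Z_0/Z_0')=\frac32\Im\zeta$. By symmetry $Z_0/Z_0'=\frac32\zeta$, and so $Z_0'$ is a positive multiple of $(i\zeta)^{-1/3}$.

Finally, $\arg Z_n'$ is bounded, and $\log|Z_n'|=\log W-\log(t_n^{-1/3}q)$ is bounded in $C^\alpha$ on the real axis near $\zeta=1$. Hence $\arg Z_n'$ is equicontinuous up to the boundary near that point, and $\vartheta(t_n,1)=-\arg Z_n'(1)\to\pi/6$. The sequence $t_n$ was arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Proposition~\ref{prop:long} gives a solitary wave for each $\hat u\in[0,c_0]$. It is smooth if $\hat u>0$, by Proposition~\ref{prop:reg}. If $\hat u=0$, it is extreme and has a $120^\circ$ corner, by Lemma~\ref{lem:corner}. Proposition~\ref{prop:speed} gives $U=\lim U_n\asymp1+\sqrt\gamma$. The rest of \eqref{eq:size} follows from $1\le Ud<2$ and $\hat y-d=\frac12(U^2-\hat u^2)$, since $\hat u\le U/4$. \qed

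\subsection{Proof of Theorem \ref{thm:stokes}}

Take $\hat u=0$ in Proposition~\ref{prop:long}. The solutions $(z_n,\psi_n)$ are Stokes waves with vorticity $\gamma$, and their wavelengths $2x_n(n,1)$ tend to infinity. By Lemma~\ref{lem:corner} they are extreme, with $120^\circ$ corners. \qed

\subsection{Proof of Theorem \ref{thm:shape}}

Consider any sequence $\gamma\to\infty$, whose index we suppress. Then $U^2\asymp\gamma$ and $\ell\asymp1/U$. For $\rho\le1$, the estimates of Section~\ref{s:prelim} and integration along $\Gamma_\rho$ give
\begin{equation}\label{eq:tower}
|z'|\lesssim\ell/\rho,\qquad|x|\lesssim\ell,\qquad|w|+|H|\lesssim U,\qquad|\Lambda|\lesssim U^3,\qquad|\psi|\lesssim1,
\end{equation}
with absolute constants. Completing the square in $\Lambda$, we introduce
\[
E=\frac{\Lambda+x/\gamma}{U^3}=\frac\gamma{U^3}\Re\int_0^\zeta\Big(H-\frac1\gamma\Big)^2z'\dd\zeta .
\]
On the axis $H$ is real and $z'>0$, so $E=0$ and $E_\xi\ge0$ there. On the top, \eqref{eq:force} and the inequality $3I\ge q^3$ yield
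\begin{equation}\label{eq:E}
E\le-\frac{(\gamma x-q)^2(\gamma x+2q)}{3U^3}+\frac x{\gamma U^3}.
\end{equation}

For each $\gamma$, let $\xi_*>0$ be any point of the top with $y-d\ge\delta(\hat y-d)=\delta U^2/2$. On the top $y\lesssim\ell(1+\log^+(1/\xi))$, and $\ell/U^2\to0$. Hence $\xi_*\to0$. Substitute $\zeta=i+\xi_*\tilde\zeta$. By \eqref{eq:tower}, the functions $E$ and $\gamma x/U$ are bounded, with gradients $O(1/|\tilde\zeta|)$. The derivative of $q^2/U^2$ along the top is $o(1/|\tilde\zeta|)$. Along a subsequence, therefore,
\[
E\to E_0,\qquad\gamma x/U\to x_0\ge0,\qquad q/U\to q_0
\]
locally uniformly away from $\tilde\zeta=0$, where $q_0\ge0$ is a constant.

The function $E_0$ is bounded and harmonic in a quadrant. It vanishes on the vertical side and is nonpositive on the horizontal side, by \eqref{eq:E}. So $E_0\le0$. Since $\partial_{\tilde\xi}E_0\ge0$ on the vertical side, the Hopf lemma forces $E_0\equiv0$. Now \eqref{eq:E} shows that $x_0=q_0$ on the whole horizontal side. At $\tilde\zeta=1$ this gives $\gamma x-q=o(U)$ at $\xi_*$. Because $q=\sqrt{2(\hat y-y)}$, this proves (i).

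For (ii), suppose that $u\ge0$ on the axis along some sequence $\gamma\to\infty$. Then $\psi$ is nondecreasing in $\eta$ there. The function $\Pi=\psi-1-\gamma x^2/2$ is harmonic and even in $\xi$. For $\rho\le1$ it is bounded, with gradient $O(1/\rho)$.

Repeat the rescaling above at the point where $y-d=\delta U^2/2$, so that $q_0^2=1-\delta$. The limit of $\Pi$ is a bounded harmonic function in a half-plane with constant boundary values, and is therefore constant. At the point $i-i\xi_*$ we get
\[
\psi=1-(1-\delta)\frac{U^2}{2\gamma}+o(1)\le\frac{\delta U^2}{2\gamma}+o(1),
\]
where we used $1=Ud-\gamma d^2/2\le U^2/(2\gamma)$. Since $\delta$ is arbitrary and $U^2\asymp\gamma$, it follows that $\psi(0,\eta)\to0$ for every $\eta<1$.

In the original variable $\zeta$, any limit of $\Pi$ thus has the Cauchy data of the constant $-1$ on the axis. Hence $\Pi\to-1$ on the unit square, up to the bed. But at $\zeta=\frac12$, Lemma~\ref{lem:base} gives
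\[
-1-\Pi=\tfrac12\gamma x^2\gtrsim\gamma b(0)^2\gtrsim1,
\]
a contradiction. So for large $\gamma$ we have $u<0$ somewhere below the crest. As the mass flux is positive, $u$ is also positive somewhere on this line, and $v$ vanishes on it by symmetry. \qed

\end{document}
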